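\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}

\begin{document}

\title{A Finite Dimensional Global Attractor for the Planar Compressible Navier--Stokes Equations at Small Mach Number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the long time dynamics of the isentropic compressible Navier--Stokes equations in a bounded planar domain with no-slip walls. The adiabatic exponent $\gamma>1$ is arbitrary, and so is the size of the stationary driving force. We prove that, for Mach numbers below a threshold fixed by the force, \emph{all} finite energy weak solutions are attracted by a compact set which consists of strong solutions without vacuum. The fractal dimension of this attractor is bounded independently of the Mach number, and finitely many solenoidal modes of the momentum determine the asymptotics of the whole state, density included. The proof rests on a Stokes decomposition of the pressure, which Avalos and Geredeli used to handle a large ambient flow in a linear flow-structure model. Here it yields a squeezing estimate between an arbitrary weak solution and a large regular one.
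\end{abstract}

\section{Introduction}

\subsection{Description of the problem}

The long time behavior of a viscous incompressible fluid in a bounded planar domain is finite dimensional. However large the driving force, every solution approaches a compact set of smooth states which has finite fractal dimension, and finitely many modes determine its asymptotics \cite{FP,Lad,temam}.

We ask whether this remains true for a compressible fluid. The density is only transported, so the system has no smoothing effect. Moreover, for large data one only has weak solutions. These may contain vacuum and unbounded density, and they are not known to be unique. We give an affirmative answer for every force, provided that the Mach number is small.

\subsection{The PDE Model}

Let $\Omega\subset\mathbb{R}^2$ be a bounded domain with $C^\infty$ boundary. The density $\rho$ and the velocity $u$ satisfy
\begin{equation}\label{cns}
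\left\{
\begin{array}{l}
\rho_t+\dv(\rho u)=0\quad\text{in }\Omega,\\
(\rho u)_t+\dv(\rho u\otimes u)+\ep^{-2}\nabla p(\rho)=Lu+\rho g\quad\text{in }\Omega,\\
u=0\ \text{ on }\partial\Omega,\qquad \int_\Omega\rho=|\Omega|.
\end{array}\right.
\end{equation}
Here $\ep\in(0,1]$ is the Mach number, and
\[
p(\rho)=\rho^\gamma/\gamma,\quad \gamma>1;\qquad Lu=\mu\Delta u+(\lambda+\mu)\nabla\dv u,\quad \mu>0,\ \lambda+\mu\ge0 .
\]
Our results concern the force $g=f$, where $f\in C^1(\overline\Omega;\mathbb{R}^2)$ is arbitrary and independent of time. Other bounded forces $g$ occur in the proofs. The corresponding incompressible system is
\begin{equation}\label{ins}
v_t+v\cdot\nabla v+\nabla\Pi=\mu\Delta v+f,\qquad \dv v=0,\qquad v|_{\partial\Omega}=0 .
\end{equation}

\subsection{Notation}

We write $\|\cdot\|_r$ for the norm of $L^r(\Omega)$, and $\|\cdot\|=\|\cdot\|_2$. Integrals without limits are taken over $\Omega$, a bar denotes the mean over $\Omega$, and a prime on a function of time denotes $d/dt$. We set
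\[
a(u,\phi)=\int\mu\nabla u:\nabla\phi+(\lambda+\mu)\dv u\dv\phi .
\]
The Leray projection is $P$, and $Q=I-P$; both are bounded on $H^1$. The space of solenoidal fields in $H^1_0$ is $\mathbf V$. The $L^2$-orthonormal eigenfunctions of the Stokes operator are $z_1,z_2,\dots$. We put $H_N=\operatorname{span}\{z_1,\dots,z_N\}$ and $P_Ny=\sum_{j\le N}(\int y\cdot z_j)z_j$ for $y\in L^1$. Since $H^1_0$ is compactly embedded in $L^2$,
\begin{equation}\label{tail}
\|Py\|\le\|P_Ny\|+\delta_N\|\nabla y\|\quad\text{for }y\in H^1_0,\qquad\text{where }\delta_N\to0 .
\end{equation}
Constants $c,C>0$ depend only on $\Omega,\gamma,\mu,\lambda,f$ and on Lebesgue exponents, unless another dependence is indicated. They never depend on $\ep$. We use freely that $H^1\subset L^r$ for all $r<\infty$.

\section{Preliminaries}

Define
\[
H(\rho|R)=\frac{p(\rho)-p(R)-p'(R)(\rho-R)}{\gamma-1},\qquad
\cE(\rho,u|R,U)=\int\tfrac12\rho|u-U|^2+\ep^{-2}H(\rho|R).
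\]
The energy is $E=\cE(\rho,u|1,0)$. A \emph{weak solution} on an open interval $I$ is a pair $(\rho,u)$ with the following properties.
\begin{enumerate}
\item[(W1)] $\rho\ge0$, $\int\rho=|\Omega|$, $u\in L^2_{loc}(I;H^1_0)$ and $E\in L^\infty_{loc}(I)$. The functions $\rho$ and $\rho u$ are weakly continuous in time, with values in $L^\gamma$ and $L^{2\gamma/(\gamma+1)}$ respectively.
\item[(W2)] The momentum equation holds in distributions. For $\cT(z)=z$, and for each $\cT\in C^1[0,\infty)$ which is constant for large $z$, one has
$\cT(\rho)_t+\dv(\cT(\rho)u)=(\cT(\rho)-\rho\cT'(\rho))\dv u$, with test functions smooth up to $\partial\Omega$.
\item[(W3)] $E'+a(u,u)\le\int\rho g\cdot u$ in distributions on $I$.
\end{enumerate}
Such solutions exist globally for finite energy data \cite{lions,FNP,Fbook}. The energy is lower semicontinuous in time. By (W3) it has essential right limits $E(t+)\ge E(t)$.

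A \emph{regular solution} on an interval $J$ is a solution $(R,U)$ of (\ref{cns}) with $R>0$ on $\overline\Omega$ and
\begin{gather*}
R\in C(J;H^2)\cap C^1(J;H^1),\qquad U\in C(J;H^2\cap H^1_0)\cap L^2_{loc}(J;H^3),\\
U_t\in C(J;L^2)\cap L^2_{loc}(J;H^1_0).
\end{gather*}
Regular solutions are weak solutions. They exist locally in time by Theorem \ref{valli} of the Appendix.

Let $(\rho,u)$ be a weak solution with force $g$, and let $(R,U)$ be a regular solution with force $\tilde g$. Throughout we write
\[
w=u-U,\qquad m=\rho u-RU=\rho w+(\rho-R)U,\qquad \cE=\cE(\rho,u|R,U).
\]
Test the equations for $(\rho,u)$ with $U$, $\frac12|U|^2$ and $p'(R)$, and combine the results with (W3). This gives the relative energy inequality of \cite{FJN}: in distributions,
\begin{equation}\label{rei}
\cE'+a(w,w)\le\int\rho w\cdot(g-\tilde g)-\int\rho w\otimes w:\nabla U-\frac{\gamma-1}{\ep^2}\int H(\rho|R)\dv U-\int\frac{\rho-R}{R}\,w\cdot LU .
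\end{equation}
In particular, weak-strong uniqueness holds. The function $\cE$ is also lower semicontinuous in time. Subtracting the two systems, we have $(\rho-R)_t+\dv m=0$ and, for test fields $\phi$ which vanish on $\partial\Omega$,
\begin{equation}\label{diff}
\frac{d}{dt}\int m\cdot\phi=\int m\cdot\phi_t+\ep^{-2}\int(p(\rho)-p(R))\dv\phi+\mathcal F(\phi),
\end{equation}
where
\begin{multline}\label{F}
\mathcal F(\phi)=\int\big[\rho w\otimes w+\rho(w\otimes U+U\otimes w)+(\rho-R)U\otimes U\big]:\nabla\phi\\
-a(w,\phi)+\int\big[\rho(g-\tilde g)+(\rho-R)\tilde g\big]\cdot\phi .
\end{multline}

\section{Statement of Main Result and Literature}

\subsection{The Main Result}

A weak solution with force $f$ is called \emph{complete} if it is defined on $\mathbb{R}$ and $\sup_{\mathbb R}E<\infty$. Following \cite{Fatt}, we set
\[
\cA_\ep=\{(\rho(0),u(0)):(\rho,u)\text{ is a complete solution}\}.
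\]
The global attractor of (\ref{ins}) is denoted by $\cA_0$.

\begin{theorem}\label{main}
There are $\ep_0>0$, $M_0$, $D$ and $N$, depending only on $\Omega,\gamma,\mu,\lambda$ and $f$, such that the following holds for $0<\ep\le\ep_0$ and $g=f$.
\begin{enumerate}
\item[(a)] Every complete solution is regular, and at all times
\[
\|u\|_{H^2}+\|u_t\|+\ep^{-2}\|\rho-1\|_{H^1}+\ep^{-1}\|\rho-1\|_{H^2}\le M_0,\qquad \tfrac12\le\rho\le\tfrac32 .
\]
The set $\cA_\ep$ is nonempty and compact in $H^1\times H^1$. The solution operators $S_\ep(t)$, $t\ge0$, are well defined on $\cA_\ep$ and map it onto itself.
\item[(b)] Every weak solution on $(0,\infty)$ satisfies
\[
\lim_{t\to\infty}\ \inf_{(R,U)\in\cA_\ep}\cE(\rho(t),u(t)|R,U)=0 .
\]
The limit is uniform over solutions for which $E(0+)$ lies in a given bounded set.
\item[(c)] The fractal (box counting) dimension of $\cA_\ep$ in $L^2\times L^2$ is at most $D$.
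\item[(d)] If two weak solutions on $(0,\infty)$ satisfy $P_N(\rho_1u_1-\rho_2u_2)\to0$ as $t\to\infty$, then $\|\rho_1-\rho_2\|_\gamma+\|\rho_1u_1-\rho_2u_2\|_1\to0$.
\item[(e)] $\sup_{(R,U)\in\cA_\ep}\operatorname{dist}_{H^1}(U,\cA_0)\to0$ as $\ep\to0$.
\end{enumerate}
\end{theorem}

\begin{remark}
The threshold $\ep_0$ does not depend on the solution. The initial energy may be arbitrarily large compared with any power of $1/\ep$, and the initial density may vanish or be unbounded. No geometric condition is placed on $\Omega$.
\end{remark}

\begin{remark}
The theorem does not cover Mach numbers above $\ep_0$, nor three dimensional flows. We also do not claim that a weak solution becomes regular in finite time; the regularity in (a) is a property of the limiting dynamics.
\end{remark}

\subsection{Literature}

For the compressible equations in one space dimension, finite dimensional attractors were obtained by Hoff and Ziane \cite{HZ}. In three dimensions, with $\gamma>5/3$, Feireisl and Petzeltov\'a \cite{FPabs} found a bounded absorbing set for weak solutions, and Feireisl \cite{Fatt} constructed a compact global attractor. These works give no information on its dimension or its regularity.

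Precise asymptotics in several dimensions are known in situations where the dynamics is trivial. For small forces near equilibrium see \cite{valli}; for weak solutions under small thermal driving see \cite{FLS}; for large potential forces see \cite{SX} and its references. Uniform estimates at small Mach number in bounded domains, such as those of \cite{MRS,GJJO}, start from regular data.

Finite dimensional attractors are also known for ``slightly compressible'' model equations \cite{GT,FG,KZ}. In these models the equation of continuity is replaced by a linear one, from which the transport term is absent. To our knowledge, Theorem \ref{main} is the first result which gives a finite dimensional global attractor for the true compressible system in more than one dimension, for forces of arbitrary size.

The transport term is the obstacle that Avalos and Geredeli \cite{AG} overcame for a linearized flow-plate system with a large ambient field $\mathbf U$. They split the pressure by means of two Stokes problems. The first part is driven by the inertia and lies in $H^1$, so that Green's formula can move the operator $\mathbf U\cdot\nabla$ onto it. The second part is bounded in $L^2$ by the viscous dissipation. Thus the $L^2$ norm of the pressure is recovered with no smallness of $\mathbf U$. We apply this splitting in the time domain, to the difference of two nonlinear solutions. A large regular solution plays the role of the ambient flow.

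Several other ideas are borrowed.
\begin{itemize}
\item Truncated pressure multipliers and the dichotomy in Proposition \ref{absorb} come from \cite{FPabs}.
\item The cancellation in Lemma \ref{acoustic} is that of Lions and Masmoudi \cite{LM}.
\item The damping of density derivatives in Lemma \ref{relax} goes back to \cite{MN,valli}.
\item The feedback in Section \ref{proof} is that of Azouani, Olson and Titi \cite{AOT}; compare the reconstruction of complete trajectories from low modes in \cite{FJKT}.
\item The final covering argument follows \cite{Lad,CL}.
\end{itemize}
The new step is a squeezing estimate in which one of the two solutions is only weak and only solenoidal modes are observed. It lets us attach to each weak solution a regular companion, driven by finitely many of its modes, to which the weak solution converges exponentially.

\section{Some Supporting Results}

\subsection{A Basic Identity for the Pressure}

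We use the two Stokes problems of \cite{AG}. For a vector field $y$ and a scalar $\chi$, let $\pi(y)$, with mean zero, and $B\chi$ be given by
\[
\left\{\begin{array}{l}-\Delta z+\nabla\pi(y)=y,\\ \dv z=0,\quad z|_{\partial\Omega}=0,\end{array}\right.
\qquad
\left\{\begin{array}{l}-\Delta B\chi+\nabla\pi_\chi=0,\\ \dv B\chi=\chi-\bar\chi,\quad B\chi|_{\partial\Omega}=0.\end{array}\right.
\]
Green's formula gives $\int y\cdot B\chi=-\int\pi(y)\chi$. Hence, by Theorem \ref{stokes}, for $1<r<\infty$,
\begin{equation}\label{B}
\|B\chi\|_{W^{1,r}}\le C\|\chi\|_r,\qquad \|B\dv Y\|_r\le C\|Y\|_r .
\end{equation}
In the second estimate $\dv Y$ is the functional $\psi\mapsto-\int Y\cdot\nabla\psi$ on $W^{1,r'}(\Omega)$; that is, the derivative has been moved onto $\pi(y)$.

Fix a concave $\cT\in C^1[0,\infty)$ with $\cT(z)=z$ for $z\le2$ and $\cT'(z)=0$ for $z\ge3$. The function $\omega=\cT(\rho)-\rho\cT'(\rho)$ is bounded and vanishes where $\rho\le2$. Assume that $\frac12\le R\le\frac32$, and set
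\[
b=\cT(\rho)-R,\qquad \phi=Bb,\qquad \cC=\int m\cdot\phi=-\int\pi(m)\,b .
\]
Then $b$ is bounded, and pointwise
\begin{equation}\label{pt}
\begin{gathered}
(p(\rho)-p(R))\,b\ge cH(\rho|R),\qquad b^2+\rho^\gamma1_{\{\rho>2\}}\le CH(\rho|R),\\
|\rho-R|\le|b|+\rho1_{\{\rho>2\}} .
\end{gathered}
\end{equation}
Since $\rho$ and $R$ have equal mass, $\bar b=-|\Omega|^{-1}\int(\rho-\cT(\rho))\le0$. By (W2), $b_t=-\dv(\cT(\rho)w+bU)+\omega\dv u$. Therefore $\phi_t=\phi_1+\phi_2$, where
\begin{equation}\label{phit}
\phi_1=B\big(-\dv(\cT(\rho)w)+\omega\dv w\big),\qquad \phi_2=B\big(-\dv(bU)+\omega\dv U\big).
\end{equation}
By (\ref{B}), $\|\phi_1\|_r\le C\|\nabla w\|$ for every $r<\infty$. Using $\phi$ in (\ref{diff}), we obtain
\begin{equation}\label{pid}
\ep^{-2}\int(p(\rho)-p(R))(b-\bar b)=\cC'-\int m\cdot\phi_t-\mathcal F(\phi).
\end{equation}
To justify this, first replace $b$ by $e^{\eta\Delta_{Neu}}b$, where $\Delta_{Neu}$ is the Neumann Laplacian. The resulting test field is smooth up to the boundary and vanishes on it, so it is admissible. The regularizations of $b$ are uniformly bounded, and the Neumann heat semigroup is strongly continuous on $L^r$ and on $W^{1,r'}$. We may therefore let $\eta\to0$.

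\subsection{Concerning an Absorbing Set}

\begin{proposition}\label{absorb}
There is $E_*$, independent of $\ep\in(0,1]$, such that every weak solution on $(t_0,\infty)$ with force $f$ satisfies $E(t)\le E_*$ for $t\ge t_0+E(t_0+)+1$. In particular, complete solutions satisfy $E\le E_*$ on $\mathbb R$. On any unit interval where $E\le E_*$, the time integral of $\|\nabla u\|^2$ is at most $C$.
\end{proposition}

\textbf{Proof of Proposition \ref{absorb}:} Consider an interval $(t,t+1)$ with $E(t+)<\infty$, and let $Y=1+\sup_{(t,t+1)}E$. We have $\|\rho\|_\gamma^\gamma\le CY$ and $\|\rho\|_1=|\Omega|$. By interpolation there is a fixed $s>1$ with $\|\rho\|_s\le CY^{1/8}$. Then (W3) gives
\begin{equation}\label{en}
E'+\tfrac\mu2\|\nabla u\|^2\le CY^{1/4},\qquad\text{and hence}\qquad Y\le2E(t+)+C .
\end{equation}

Suppose that $E((t+1)+)>E(t+)-1$. By (\ref{en}), $\int_t^{t+1}\|\nabla u\|^2\le CY^{1/4}$. We apply (\ref{pid}) with $(R,U)=(1,0)$ and $\tilde g=0$. Jensen's inequality gives $\int(p(\rho)-p(1))\ge0$, and $\bar b\le0$, so the term with $\bar b$ can be dropped. Also $\phi_2=0$, and $\|\phi\|_{W^{1,r}}\le C$ for all $r<\infty$. Since $\int\rho|u|^2\le CY^{1/8}\|\nabla u\|^2$, we find from (\ref{pt}) that
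\[
cE\le\cC'+CY^{1/8}(1+\|\nabla u\|^2),\qquad |\cC|\le CY^{1/2}.
\]
Thus $\int_t^{t+1}E\le CY^{1/2}$. By (\ref{en}) once more,
\[
E(t+)-1<E((t+1)+)\le\int_t^{t+1}E+CY^{1/4}\le C(1+E(t+))^{1/2}.
\]
This forces $E(t+)\le E_0$ for a fixed $E_0$.

So on each unit interval, either the energy starts below $E_0$ or it drops by at least one. It therefore falls below $E_0$ within $E(t_0+)+1$ units of time. Afterwards it stays below a fixed $E_*$, by the same alternative and the second bound in (\ref{en}). The last assertion follows from (\ref{en}). \ \ $\square$

\subsection{Concerning the Difference of Two Solutions}

For a regular solution put
\[
\Theta=\ep^{-2}(p(R)-p(1)),\qquad \cD=\|U\|_{H^3}+\|\Theta\|_{H^2}.
\]
We say that it is \emph{$(K,M)$-regular} on $J$ if, for all $t\in J$,
\begin{gather}
\|\nabla U\|\le K,\label{R1}\\
\|U\|_{H^2}+\|U_t\|+\ep^{-1}\|\dv U\|+\|\Theta\|_{H^1}+\ep\|\Theta\|_{H^2}\le M,\qquad \int_{J\cap[t,t+1]}\cD^2\le M^2 .\label{R2}
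\end{gather}
When $\ep M$ is small, these bounds and Agmon's inequality give $\frac12\le R\le\frac32$ and
\begin{equation}\label{R3}
\|R-1\|_{H^1}\le C\ep^2M,\qquad\|R-1\|_{H^2}\le C\ep M,\qquad\|\dv U\|_\infty\le C(\ep M\cD)^{1/2}.
\end{equation}
In this subsection we assume:

\medskip
\noindent\textbf{(H)} \emph{On an interval $J$, $(\rho,u)$ is a weak solution with force $g$ and $E\le M$, and $(R,U)$ is a $(K,M)$-regular solution with force $\tilde g$. Both forces are bounded by $M$.}
\medskip

The symbol $o(1)$ denotes a quantity bounded by a function of $\ep$ which tends to zero with $\ep$. This function may depend on $K$, $M$ and other parameters fixed before $\ep$. It does not depend on $t$, $J$ or the solutions. We always take $\ep$ small in terms of these parameters, and we set
\[
\Xi=\|\nabla w\|+\cE^{1/2},\qquad\mathfrak g=\|g-\tilde g\|_\infty,\qquad e=\Big(\int H(\rho|R)\Big)^{1/2},\qquad q=\min(\gamma,2).
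\]
Under (H) we have $\cE\le C(M)$, and so $e\le\ep\cE^{1/2}=o(1)$. By (\ref{pt}),
\begin{equation}\label{hol}
\int|\rho-R||\chi|\le C\big(e\|\chi\|+e^{2/q}\|\chi\|_{q'}\big)\le Ce\|\chi\|_{q'} .
\end{equation}
Consequently
\begin{equation}\label{small}
\|\rho-1\|_q=o(1),\qquad\|m-w\|_1=o(1)\Xi,\qquad\int\rho|w|^2\le C\|\nabla w\|^2 .
\end{equation}

\subsubsection{Recovery of the Potential Energy}

\begin{lemma}\label{pressure}
Under (H), $|\cC|=o(1)\cE$ and
\[
c_1\cE\le\cC'+C_1\|\nabla w\|^2+o(1)(\Xi^2+\mathfrak g^2),
\]
where $c_1,C_1>0$ do not depend on $K$ or $M$.
\end{lemma}

\textbf{Proof of Lemma \ref{pressure}:} Call a function $\chi$ \emph{small} if $\|\chi\|_r\le C(r,M)e^{2/r}$ for all $r\in[2,\infty)$. For such $\chi$, the bound $\rho\le\frac32+|\rho-R|$ and (\ref{hol}) give
\begin{equation}\label{sm}
\int(\rho|w|+|\rho-R|)|\chi|\le C(M)\big(e\|\nabla w\|+e^2\big)=o(1)\Xi^2 .
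\end{equation}
Here the first inequality of (\ref{hol}) is applied to $\chi$, using $2/q+2/q'=2$, and the second is applied to $|w||\chi|$.

By (\ref{pt}) and (\ref{B}), $b$ and $\nabla\phi$ are small, with constants independent of $M$, and $\|\phi\|_r\le Ce$ for $r<\infty$. The field $\phi_2$ is small as well. Indeed, $U$ is bounded, and for $r>2$ and $1/s=1/2+1/r$,
\[
\|B(\omega\dv U)\|_r\le C\|\omega\dv U\|_s\le C\|\omega\|\,\|\dv U\|_r\le CMe .
\]
It follows first that $|\cC|\le C\cE^{1/2}e+CMe^2=o(1)\cE$.

We now estimate the right side of (\ref{pid}). By (\ref{hol}),
\[
\Big|\int m\cdot\phi_1\Big|\le C\|\nabla w\|^2+CMe\|\nabla w\| ,
\]
and $\int m\cdot\phi_2=o(1)\Xi^2$ by (\ref{sm}). In (\ref{F}), the term with $\rho w\otimes w$ is at most $C\|\nabla w\|^2$. The other convective terms and the term with $\tilde g$ alone are covered by (\ref{sm}). The two remaining terms are at most $Ce(\|\nabla w\|+\mathfrak g)$.

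On the left side of (\ref{pid}), $|\bar b|\le Ce^2$ and $\|p(\rho)-p(R)\|_1\le Ce$. So the term with $\bar b$ is $o(1)\cE$. By (\ref{pt}) the other term is at least $c\ep^{-2}e^2$. Adding the last bound of (\ref{small}) gives the result. \ \ $\square$

\subsubsection{Averaging of the Acoustic Part}

The strain $\nabla U$ is large, while acoustic waves are only known to be damped at a fixed rate. The next lemma shows that their interaction with the strain is a time derivative, up to small errors.

\begin{lemma}\label{acoustic}
Assume (H), and let $Z(t)\in H^1_0$ satisfy $\|\nabla Z\|\le K$, $\|Z_t\|\le M$ and $\|\dv Z\|\le\ep M$. For each $\delta>0$ there is a locally absolutely continuous function $\mathcal G(t)$, with $|\mathcal G|\le C(\delta,K,M)\cE$, such that
\[
\Big|\int Qw\otimes Qw:\nabla Z-\ep\mathcal G'\Big|\le\delta\,\Xi^2+o(1)(\Xi^2+\mathfrak g^2).
\]
\end{lemma}

\textbf{Proof of Lemma \ref{acoustic}:} Let $\psi_j$ be the orthonormal nonconstant Neumann eigenfunctions, with $-\Delta\psi_j=k_j^2\psi_j$. The fields $\xi_j=\nabla\psi_j/k_j$ form an orthonormal basis of the range of $Q$, and $\dv\xi_j=-k_j\psi_j$. Put
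\[
w_j=\int w\cdot\xi_j,\qquad\zeta=\sum_{j\le n}w_j\xi_j .
\]
Since $\sum k_j^2w_j^2=\|\dv w\|^2$, we have $\|Qw-\zeta\|\le k_n^{-1}\|\dv w\|$ and $\|Qw-\zeta\|_{H^1}\le C\|\dv w\|$. Thus $\|Qw-\zeta\|_4\le Ck_n^{-1/2}\|\nabla w\|$. We fix $n$ so large that replacing $Qw$ by $\zeta$ costs at most $\frac\delta2\|\nabla w\|^2$.

As $\zeta$ is a gradient, $\dv(\zeta\otimes\zeta)=\zeta\dv\zeta+\frac12\nabla|\zeta|^2$. Hence, with $c_{ij}=\int\psi_i\,Z\cdot\xi_j$,
\begin{equation}\label{zz}
\int\zeta\otimes\zeta:\nabla Z=\sum_{i,j\le n}c_{ij}k_iw_iw_j+\frac12\int|\zeta|^2\dv Z=\sum_{i,j\le n}c_{ij}k_iw_iw_j+o(1)\Xi^2 .
\end{equation}

The fields $\xi_j$ do not vanish on $\partial\Omega$, but they are tangent to it. Cutting them off in a thin boundary strip therefore keeps their divergence bounded. So for each $\tau>0$ there are $\tilde\xi_j\in C_c^\infty(\Omega)$ with
\[
\|\tilde\xi_j-\xi_j\|+\|\dv(\tilde\xi_j-\xi_j)\|_{q'}\le\tau .
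\]
Define
\[
\alpha_j=\ep^{-1}\int(\rho-R)\psi_j,\qquad\beta_j=\int m\cdot\tilde\xi_j,\qquad\mathcal G=\sum_{i,j\le n}c_{ij}\alpha_i\beta_j .
\]
By (\ref{hol}), both $\alpha_j$ and $\beta_j$ are $O(\cE^{1/2})$. The equation of continuity and (\ref{small}) give
\[
\ep\alpha_j'=k_jw_j+o(1)\Xi,\qquad\beta_j=w_j+O(\tau)\Xi+o(1)\Xi ,
\]
where the constants in $O(\tau)$ do not depend on $\tau$.

Next we use (\ref{diff}) with $\phi=\tilde\xi_j$. We have $\ep\mathcal F(\tilde\xi_j)=o(1)(\Xi+\mathfrak g)$ and
\[
p(\rho)-p(R)=(\rho-R)+(p'(R)-1)(\rho-R)+(\gamma-1)H(\rho|R).
\]
The last two terms have $L^1$ norm $o(1)\ep\cE^{1/2}$. Therefore, by (\ref{hol}),
\[
\ep\beta_j'=-k_j\alpha_j+O(\tau)\Xi+o(1)(\Xi+\mathfrak g).
\]
Since $\ep c_{ij}'=o(1)$, these relations yield
\[
\ep\mathcal G'=\sum_{i,j\le n}c_{ij}\big(k_iw_iw_j-k_j\alpha_i\alpha_j\big)+O(\tau)\Xi^2+o(1)(\Xi^2+\mathfrak g^2).
\]
With $r=\sum_{i\le n}\alpha_i\psi_i$,
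\[
\sum_{i,j\le n} c_{ij}k_j\alpha_i\alpha_j=\int r\,Z\cdot\nabla r=-\frac12\int r^2\dv Z=o(1)\cE .
\]
We compare with (\ref{zz}) and choose $\tau$ small. \ \ $\square$

\subsubsection{The Squeezing Estimate}

For $y\in H^1_0$ and $\|\nabla Z\|\le K$, Ladyzhenskaya's inequality gives
\[
\Big|\int(Py\otimes y+Qy\otimes Py):\nabla Z\Big|\le CK\|Py\|^{1/2}\|\nabla y\|^{3/2}.
\]
By Young's inequality and (\ref{tail}), we can fix $N$ and $\kappa$, \emph{depending on $K$ but not on $M$}, so that
\begin{equation}\label{Nk}
\Big|\int(Py\otimes y+Qy\otimes Py):\nabla Z\Big|\le\frac\mu4\|\nabla y\|^2+\frac\kappa2\|P_Ny\|^2 .
\end{equation}

\begin{proposition}\label{squeeze}
Assume (H), let $g-\tilde g$ take values in $H_N$, and let $\ep$ be small in terms of $K$ and $M$. Then for almost every $s\in J$ and all $t>s$ in $J$,
\begin{multline}\label{sq}
\cE(t)+\int_{\max(s,t-1)}^t\|\nabla w\|^2\,d\tau\le C(K)e^{-c(t-s)}\cE(s)\\
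+C(K)\int_s^te^{-c(t-\tau)}\big(\|P_Nm\|^2+\|g-\tilde g\|^2\big)\,d\tau .
\end{multline}
If $\tilde g=g+2\kappa P_Nm$, the last integral can be omitted. If both solutions are regular, every $s$ is allowed.
\end{proposition}

\textbf{Proof of Proposition \ref{squeeze}:} We estimate the four terms on the right side of (\ref{rei}). By (\ref{hol}), the first equals $\int m\cdot(g-\tilde g)+o(1)(\cE+\mathfrak g^2)$. By (\ref{R3}), the third is $o(1)(1+\cD^2)\cE$. The fourth is at most
\[
Ce\|\nabla w\|\,\|LU\|_{H^1}\le C\ep(\|\nabla w\|^2+\cD^2\cE).
\]

In the second term, (\ref{small}) and (\ref{R2}) let us replace $\rho$ by $1$ at the cost of $o(1)\|\nabla w\|^2$. We then split
\[
w\otimes w=(Pw\otimes w+Qw\otimes Pw)+Qw\otimes Qw .
\]
To the first part we apply (\ref{Nk}), together with $\|P_Nw\|^2\le2\|P_Nm\|^2+o(1)\Xi^2$. To the second we apply Lemma \ref{acoustic} with $Z=U$. The outcome is
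\[
(\cE+\ep\mathcal G)'+\tfrac{3\mu}4\|\nabla w\|^2\le\kappa\|P_Nm\|^2+\int m\cdot(g-\tilde g)+\delta\Xi^2+o(1)(\Xi^2+\cD^2\cE+\mathfrak g^2).
\]

We add $\theta=\mu/(4C_1)$ times the inequality of Lemma \ref{pressure}, and fix $\delta$ small compared with $\mu$ and $\theta c_1$. The function $\mathcal L=\cE+\ep\mathcal G-\theta\cC$ lies between $\frac12\cE$ and $2\cE$. As all norms on $H_N$ are equivalent, it satisfies
\[
\mathcal L'+2c(\mathcal L+\|\nabla w\|^2)\le o(1)(1+\cD^2)\mathcal L+\kappa\|P_Nm\|^2+\int P_Nm\cdot(g-\tilde g)+o(1)\|g-\tilde g\|^2 .
\]
By (\ref{R2}), the integral of $o(1)(1+\cD^2)$ over $[s,t]$ is at most $c(t-s)+1$. Gronwall's lemma gives (\ref{sq}) for almost all $t$, and lower semicontinuity gives it for all $t$.

If $\tilde g-g=2\kappa P_Nm$, the last three terms add up to $(-\kappa+o(1))\|P_Nm\|^2\le0$. \ \ $\square$

\subsection{Concerning the Limit $\ep\to0$}

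The pressure disappears when the momentum equation is tested with $z_j$. So a weak solution with force $f$ and $E\le E_*$ satisfies
\begin{equation}\label{modes}
\Big|\frac d{dt}\int\rho u\cdot z_j\Big|\le C(j)(1+\|\nabla u\|).
\end{equation}
Let $K_0$ be the constant given by Theorem \ref{2d} for the bound $\|v\|^2\le2E_*$, and put
\[
\mathfrak B=\{v\in\mathbf V\cap H^2:\|v\|_{H^2}\le K_0\}.
\]
The following is a version of the theorem of \cite{LM}.

\begin{lemma}\label{limit}
Let $\ep_n\to0$, and let $(\rho_n,u_n)$ be weak solutions with force $f$. Suppose that on each compact subinterval of an open interval $I$ they satisfy $E\le E_*$ for large $n$. Then a subsequence of $\rho_nu_n$ converges in $C_{loc}(I;\mathbf V')$ to a weak solution $v$ of (\ref{ins}) with $\|v\|^2\le2E_*$.

Consequently $\operatorname{dist}_{\mathbf V'}(\rho u(t),\mathfrak B)\to0$ as $\ep\to0$, uniformly over weak solutions with $E\le E_*$ on $(t-1,t+1)$.
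\end{lemma}

\textbf{Proof of Lemma \ref{limit}:} The momenta are bounded in $L^{2\gamma/(\gamma+1)}$, so they stay in a compact subset of $\mathbf V'$. With (\ref{modes}), the Arzel\`a--Ascoli theorem gives a limit $v$ in $C_{loc}(I;\mathbf V')$. The bound on $\|v\|$ follows by lower semicontinuity.

Hypothesis (H) holds with $(R,U)=(1,0)$ and $\tilde g=0$. By (\ref{small}) and the equation of continuity, $u_n\rightharpoonup v$ in $L^2_{loc}(I;H^1_0)$ and $\dv v=0$. By (\ref{tail}) and (\ref{small}), $Pu_n\to v$ in $L^2_{loc}(I;L^2)$, whereas $Qu_n\rightharpoonup0$.

Lemma \ref{acoustic}, with $Z=z_j$ and $\delta$ arbitrary, shows that $\int Qu_n\otimes Qu_n:\nabla z_j\to0$ in distributions on $I$. Hence $\int\rho_nu_n\otimes u_n:\nabla z_j\to\int v\otimes v:\nabla z_j$ in distributions. The other terms pass to the limit directly, so $v$ solves (\ref{ins}). The last assertion follows by contradiction from Theorem \ref{2d}. \ \ $\square$

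\subsection{A Priori Estimates for Regular Solutions}

Let $(-L)^{-1}$ be the inverse of $-L$ with Dirichlet conditions, and set
\[
\cS=-\dv(-L)^{-1}\nabla,\qquad|\Theta|_k=\|\nabla\Theta\|_{H^{k-1}}\quad(k=1,2).
\]
The operator $\cS$ is bounded on $H^k/\mathbb R$, and $|\cdot|_k$ is a Hilbert norm on this space.

\begin{lemma}\label{relax}
For $k=1,2$ there is a quadratic form $\mathcal Q_k$, equivalent to $|\cdot|_k^2$, with the following property. Let $U\in L^2(J;H^3\cap H^1_0)$, $\Theta\in C(J;H^2)\cap C^1(J;H^1)$ and $\Psi\in L^2(J;H^2)$ satisfy
$\ep^2(\Theta_t+U\cdot\nabla\Theta)+\cS\Theta=\Psi$. Then
\[
\ep^2\mathcal Q_k(\Theta)'+c\,\mathcal Q_k(\Theta)\le C|\Psi|_k^2+C\ep^4\|U\|_{H^3}^2|\Theta|_k^2 .
\]
\end{lemma}

\textbf{Proof of Lemma \ref{relax}:} \emph{Step 1: the spectrum of $\cS$.} Let $\operatorname{Re}z\ge0$, and let $\chi\in H^k$ have mean zero. We solve $(z+\cS)\Theta=\chi$.

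If $z=0$, take $W\in H^{k+1}\cap H^1_0$ and $\pi\in H^k$ with $-\mu\Delta W+\nabla\pi=0$ and $\dv W=\chi$. Put $\Theta=\pi+(\lambda+\mu)\chi$.

If $z\ne0$, solve the Dirichlet problem
\[
-\mu\Delta W-(\lambda+\mu+z^{-1})\nabla\dv W=-z^{-1}\nabla\chi .
\]
It is coercive, since $\operatorname{Re}z^{-1}\ge0$, and so $W\in H^{k+1}$. Put $\Theta=z^{-1}(\chi-\dv W)$.

In both cases $-LW+\nabla\Theta=0$. Thus $\dv W=\cS\Theta$ and $(z+\cS)\Theta=\chi$. The operator $z+\cS$ is also injective, because $(\cS\Theta,\Theta)_{L^2}>0$ for nonconstant $\Theta$. The spectrum of the bounded operator $\cS$ on $H^k/\mathbb R$ therefore lies in the open right half plane. Hence $|e^{-\theta\cS}\Theta|_k\le Ce^{-c\theta}|\Theta|_k$, and
\[
\mathcal Q_k(\Theta)=\int_0^\infty|e^{-\theta\cS}\Theta|_k^2\,d\theta
\]
is equivalent to $|\Theta|_k^2$.

\emph{Step 2: a commutator.} Let $W=(-L)^{-1}\nabla\Theta$. The field $U\cdot\nabla W$ vanishes on $\partial\Omega$, because $U$ does. It satisfies
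\[
-L(U\cdot\nabla W)=\nabla(U\cdot\nabla\Theta)+Y,
\]
where $Y$ is a sum of terms $\nabla U\,\nabla\Theta$, $\nabla U\,\nabla^2W$ and $\nabla^2U\,\nabla W$. Thus $\|Y\|_{H^{k-1}}\le C\|U\|_{H^3}|\Theta|_k$. Applying $\dv(-L)^{-1}$, we get
\[
\cS(U\cdot\nabla\Theta)-U\cdot\nabla\cS\Theta=\dv(-L)^{-1}Y-\nabla U:(\nabla W)^T .
\]
The right side is bounded in $H^k$ by $C\|U\|_{H^3}|\Theta|_k$. By Duhamel's formula,
\[
\big|[U\cdot\nabla,e^{-\theta\cS}]\Theta\big|_k\le C\theta e^{-c\theta}\|U\|_{H^3}|\Theta|_k .
\]

\emph{Step 3.} Modulo constants, $\Theta_\theta=e^{-\theta\cS}\Theta$ solves
\[
\ep^2(\partial_t+U\cdot\nabla)\Theta_\theta=\partial_\theta\Theta_\theta+e^{-\theta\cS}\Psi+\ep^2[U\cdot\nabla,e^{-\theta\cS}]\Theta .
\]
In the usual $H^k$ energy estimate for this transport equation, the transport term contributes at most $C\ep^2\|U\|_{H^3}|\Theta_\theta|_k^2$. We integrate that estimate over $\theta>0$ and obtain
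\[
\ep^2\mathcal Q_k(\Theta)'+|\Theta|_k^2\le C|\Theta|_k\big(|\Psi|_k+\ep^2\|U\|_{H^3}|\Theta|_k\big).
\]
Young's inequality finishes the proof. \ \ $\square$

\medskip
From now on we fix $K=K_0+1$, and with it $N$ and $\kappa$ as in (\ref{Nk}).

\begin{proposition}\label{apriori}
For each $\Lambda$ there is $M_1=M_1(\Lambda)$ with the following property. Let $M$ be arbitrary, and let $\ep$ be small in terms of $\Lambda$ and $M$. Let $(R,U)$ be $(K,M)$-regular on $[0,T]$, with initial data $(1,v_0)$, $v_0\in\mathfrak B$, and with force $f+h$. Assume that $h\in H^1(0,T;H_N)$ and, for all $t$,
\begin{equation}\label{h}
\|h(t)\|\le\Lambda,\qquad\int_{[0,T]\cap[t,t+1]}\|h'\|^2\le\Lambda^2 .
\end{equation}
Then $(R,U)$ is $(K,M_1)$-regular on $[0,T]$.
\end{proposition}

\textbf{Proof of Proposition \ref{apriori}:} In this proof $C$ may depend on $\Lambda$, but not on $M$ or $T$.

\emph{Step 1: time derivatives.} Testing with $z_1,\dots,z_N$ and using (\ref{R1}), we find $\|P_N(RU)_t\|\le C$. We apply (\ref{sq}) with $s=0$ and $(\rho,u)=(R,U)(\cdot+\tau)$, enlarging $M$ in (H) if necessary. Dividing by $\tau^2$ and letting $\tau\to0$, we get
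\[
X(t)^2+\int_{\max(0,t-1)}^t\|\nabla U_t\|^2\le C(X(0)^2+1),\qquad X^2=\|U_t\|^2+\ep^{-2}\|R_t\|^2 .
\]
At $t=0$ we have $R_t=0$ and $U_t=Lv_0-v_0\cdot\nabla v_0+f+h(0)$. Hence
\begin{equation}\label{X}
X(t)^2+\int_{\max(0,t-1)}^t\|\nabla U_t\|^2\le C .
\end{equation}
Since $R\dv U=-R_t-U\cdot\nabla R$, (\ref{R3}) gives $\ep^{-1}\|\dv U\|\le C+C\ep M^2\le C$.

\emph{Step 2: space derivatives.} The system can be written as
\begin{gather*}
-LU+\nabla\Theta=F:=R(f+h-U_t-U\cdot\nabla U),\\
\ep^2(\Theta_t+U\cdot\nabla\Theta)+(1+\gamma\ep^2\Theta)\dv U=0 .
\end{gather*}
The first equation gives $\dv U=\cS\Theta+\dv(-L)^{-1}F$ and
\begin{equation}\label{ell}
\|U\|_{H^{k+1}}\le C(|\Theta|_k+\|F\|_{H^{k-1}}).
\end{equation}
By (\ref{R1}), (\ref{R3}), (\ref{X}) and Ladyzhenskaya's inequality,
\[
\|F\|\le C(1+\|U\|_{H^2}^{1/2}),\qquad\|F\|_{H^1}\le C(1+\|\nabla U_t\|+\|U\|_{H^2}^2).
\]
The mass constraint implies that a weighted mean of $\Theta$ vanishes, with a weight between two positive constants. So $\|\Theta\|_{H^k}\le C|\Theta|_k$.

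Lemma \ref{relax} applies with $\Psi=-\dv(-L)^{-1}F-\gamma\ep^2\Theta\dv U$. By (\ref{R2}) it yields
\[
\ep^2\mathcal Q_k'+c\,\mathcal Q_k\le C\|F\|_{H^{k-1}}^2+C\ep^{6-2k}M^2\cD^2,\qquad\mathcal Q_k(0)=0 .
\]

For $k=1$ this gives $\mathcal Q_1\le C\sup_t\|F\|^2+C\ep^2M^4$. By (\ref{ell}), the number $A=\sup_t(\|U\|_{H^2}+|\Theta|_1)$ satisfies $A\le C(1+A^{1/2})$. Therefore $A\le C$.

For $k=2$, the right side now has integral at most $C+C\ep^2M^4\le C$ over every unit interval. Hence $\ep^2\mathcal Q_2\le C$, and the integral of $\mathcal Q_2$ over every unit interval is at most $C$. By (\ref{ell}) the same is true of $\cD^2$. \ \ $\square$

\section{The Proof of Theorem \ref{main}}\label{proof}

We first attach a regular solution to each weak solution which has entered the absorbing set.

\begin{lemma}\label{track}
There are $M$ and $\ep_0>0$ such that the following holds for $\ep\le\ep_0$. Let $(\rho,u)$ be a weak solution with force $f$ and $E\le E_*$ on $(t_0-1,\infty)$. Then there is a $(K,M)$-regular solution $(R,U)$ on $[t_0,\infty)$ with force $f+h$, where
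\begin{equation}\label{feedback}
h=2\kappa P_N(\rho u-RU),
\end{equation}
such that
\begin{equation}\label{decay}
\cE(\rho,u|R,U)(t)+\|h(t)\|^2\le Ce^{-c(t-t_0)}\quad\text{for }t\ge t_0 .
\end{equation}
\end{lemma}

\textbf{Proof of Lemma \ref{track}:} \emph{Step 1: local construction.} We prescribe $(R,U)(t_0)=(1,v_0)$, where $v_0\in\mathfrak B$ is a point nearest to $\rho u(t_0)$ in $\mathbf V'$.

On a short interval, consider the functions $h$ with values in $H_N$ which have the initial value dictated by (\ref{feedback}) and satisfy $\int\|h'\|^2dt\le1$. They form a convex set which is compact in the uniform norm. For each such $h$, Theorem \ref{valli} gives a regular solution $(R,U)$. The right side of (\ref{feedback}) depends continuously on $h$, by (\ref{rei}). It lies in the same set if the interval is short, by (\ref{modes}) and its analogue for $RU$. Schauder's theorem gives a fixed point. The construction can be repeated, with steps bounded below on bounded time intervals, as long as $R$, $1/R$ and $U$ stay bounded in $H^2$.

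\emph{Step 2: the bound (\ref{R2}).} As long as (\ref{R1}) holds and $\frac12\le R\le\frac32$, the feedback satisfies (\ref{h}) with a fixed $\Lambda$. This follows from (\ref{modes}), its analogue for $RU$, and Proposition \ref{absorb}. No higher norm of $U$ enters. We take $M=2M_1(\Lambda)$, with $M_1$ large enough to cover the initial data.

Let $[t_0,t_1)$ be the maximal interval on which the solution is $(K,M)$-regular. By Proposition \ref{apriori}, it is $(K,M/2)$-regular there if $\ep$ is small. So if $t_1<\infty$, the solution continues past $t_1$, and necessarily
\begin{equation}\label{exit}
\|\nabla U(t_1)\|=K .
\end{equation}

\emph{Step 3: the bound (\ref{R1}).} Suppose that (\ref{exit}) occurs for a sequence of solutions with $\ep_n\to0$. Translate time so that $t_1=0$ and $t_0=-T_n$, and assume that $T_n\to T\in[0,\infty]$. By Lemma \ref{limit}, a subsequence of $\rho_nu_n$ converges in $C_{loc}((-T-1,\infty);\mathbf V')$ to a solution $v$ of (\ref{ins}). By Theorem \ref{2d}, $v(t)\in\mathfrak B$ for all finite $t\ge-T$.

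Extend $U_n$ by its initial value to $t<-T_n$. By (\ref{R2}), a subsequence converges in $C_{loc}((-\infty,0];H^1)$ to a field $\tilde v$ with values in $\mathbf V$ and $\|\nabla\tilde v\|\le K$. Also $R_n\to1$ uniformly. On $(-T,0)$ the field $\tilde v$ thus solves (\ref{ins}) with the additional force $2\kappa P_N(v-\tilde v)$. For $y=v-\tilde v$ we obtain
\[
\tfrac12(\|y\|^2)'+\mu\|\nabla y\|^2+2\kappa\|P_Ny\|^2=-\int y\otimes y:\nabla\tilde v .
\]
Since $Qy=0$, (\ref{Nk}) shows that $(\|y\|^2)'+c\|y\|^2\le0$.

If $T<\infty$, then $y(-T)=0$, by the choice of $v_0$ and the last assertion of Lemma \ref{limit}. If $T=\infty$, then $y$ is bounded on $(-\infty,0]$. In either case $y(0)=0$. Hence
\[
K=\lim_n\|\nabla U_n(0)\|=\|\nabla v(0)\|\le K_0=K-1,
\]
which is absurd. So $t_1=\infty$ for all sufficiently small $\ep$.

\emph{Step 4.} Hypothesis (H) holds on $[t_0,\infty)$, with $M$ replaced by a fixed larger number, and $\cE\le C$. The second assertion of Proposition \ref{squeeze} gives the decay of $\cE$. Finally $\|h\|\le C\|m\|_1\le C\cE^{1/2}$. \ \ $\square$

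\medskip
We now fix $\ep\le\ep_0$, with $\ep_0$ small enough for all the uses of Proposition \ref{squeeze} below. The following compactness property will be used three times.

\medskip
\noindent\textbf{(C)} \emph{Let $(R_n,U_n)$ be $(K,M)$-regular on intervals which exhaust $\mathbb R$, with forces $f+h_n$, where $h_n\to0$ locally uniformly. Then a subsequence converges in $C_{loc}(\mathbb R;H^s\times H^s)$, for each $s<2$, to a complete solution which is $(K,M)$-regular.}
\medskip

Indeed, $R_n$ and $U_n$ are bounded in $H^2$, and their time derivatives are bounded in $L^2$. The limit solves (\ref{cns}), satisfies the energy equality, and inherits (\ref{R1})--(\ref{R2}). It has the time continuity of a regular solution by Theorem \ref{valli} and weak-strong uniqueness.

\medskip
\textbf{Proof of (a).} Let $(\rho,u)$ be complete. By Proposition \ref{absorb}, $E\le E_*$ on $\mathbb R$. We apply Lemma \ref{track} with $t_0=-n$. By (\ref{decay}) and (C), the resulting solutions $(R_n,U_n)$ have a $(K,M)$-regular limit $(R,U)$, and $\cE(\rho,u|R,U)=0$ at all times. So $(\rho,u)=(R,U)$, and the stated bounds follow from (\ref{R2}) and (\ref{R3}).

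Compactness of $\cA_\ep$ follows from (C). Weak-strong uniqueness defines $S_\ep(t)$. Since translates of complete solutions are complete, $S_\ep(t)\cA_\ep=\cA_\ep$. That $\cA_\ep$ is nonempty will follow from (b), because weak solutions exist.

\medskip
\textbf{Proof of (b).} Take weak solutions $(\rho_n,u_n)$ with $E(0+)$ bounded, and times $t_n\to\infty$. By Proposition \ref{absorb}, Lemma \ref{track} applies to all of them with one $t_0$. Let $(R_n,U_n)$ be their regular companions. By (\ref{decay}) and (C), a subsequence of $(R_n,U_n)(t_n)$ converges in $H^1\times H^1$ to some $(R,U)\in\cA_\ep$. At time $t_n$,
\[
\cE(\rho_n,u_n|R,U)\le C\big(\cE(\rho_n,u_n|R_n,U_n)+\|U_n-U\|_{H^1}^2+\ep^{-2}\|R_n-R\|^2\big)\to0 .
\]
As the sequences were arbitrary, this proves (b) with its uniformity. For a single solution with $E(0+)=\infty$, we start from a positive time.

\medskip
\textbf{Proof of (c).} On $\cA_\ep$ we use the distance
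\[
d=\|u-U\|+\ep^{-1}\|\rho-R\| .
\]
For fixed $\ep$ it is equivalent to the distance of $L^2\times L^2$, so it gives the same dimension. By (a), $d^2$ is comparable to $\cE$, uniformly in $\ep$.

For two trajectories on $\cA_\ep$, let $y=P_Nm$. We use (\ref{diff}) with $\phi=z_j$, writing $a(w,z_j)=-\int w\cdot Lz_j$. This gives $\|y\|+\|y'\|\le Cd$. Proposition \ref{squeeze} gives
\[
d(t)^2\le Ce^{-ct}d(0)^2+C\int_0^te^{-c(t-\tau)}\|y\|^2d\tau .
\]
In particular $d(t)\le Ce^{Ct}d(0)$. So there are $T$, $C_2$ and $C_3$, independent of $\ep$, such that
\begin{equation}\label{qs}
d(T)\le\tfrac14d(0)+C_2\sup_{[0,T]}\|y\|,\qquad\sup_{[0,T]}(\|y\|+\|y'\|)\le C_3d(0).
\end{equation}

By the Arzel\`a--Ascoli theorem, the set of functions $[0,T]\to H_N$ with $\|y\|+\|y'\|\le C_3$ is a union of $n_0$ sets of uniform diameter at most $1/(4C_2)$. The number $n_0$ does not depend on $\ep$.

Let $\mathcal U\subset\cA_\ep$ have diameter at most $r$, and fix one of its points. Sort the points of $\mathcal U$ into $n_0$ classes according to the function $y/r$, computed relative to the fixed point. Two points of the same class satisfy $\sup_{[0,T]}\|y\|\le r/(4C_2)$. By (\ref{qs}), their images under $S_\ep(T)$ are at distance at most $r/2$. Thus $S_\ep(T)\mathcal U$ is covered by $n_0$ sets of diameter at most $r/2$.

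Since $S_\ep(T)\cA_\ep=\cA_\ep$, induction shows that $\cA_\ep$ is covered by $n_0^k$ sets of diameter at most $2^{-k}\operatorname{diam}\cA_\ep$. Its dimension is therefore at most $D=\log_2n_0$.

\medskip
\textbf{Proof of (d).} Both solutions eventually satisfy $E\le E_*$. Let $(R,U)$ be the regular companion of $(\rho_1,u_1)$. By (\ref{decay}) and the hypothesis, $h\to0$ and $P_N(\rho_2u_2-RU)\to0$. We apply (\ref{sq}) to $(\rho_2,u_2)$ and $(R,U)$, and find that $\cE(\rho_2,u_2|R,U)\to0$. The same holds for the first solution. By (\ref{pt}) and (\ref{hol}), $\|\rho_i-R\|_\gamma+\|\rho_iu_i-RU\|_1\to0$ for $i=1,2$.

\medskip
\textbf{Proof of (e).} Let $\ep_n\to0$, and let $(R_n,U_n)$ be complete solutions. By (a), $R_n\to1$ uniformly, and a subsequence of $U_n$ converges in $C_{loc}(\mathbb R;H^1)$. The limit is a solution of (\ref{ins}) which is bounded on $\mathbb R$. Its value at $t=0$ belongs to $\cA_0$, by Theorem \ref{2d}. This completes the proof of Theorem \ref{main}. \ \ $\square$

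\section{Appendix}

We record the classical results used above. In all of them $\Omega$ is bounded and smooth.

\begin{theorem}\label{valli}
(See \cite{valli}; the proof, given there in three d
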